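\documentclass[10pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\setlist[enumerate,1]{leftmargin=8mm,label=(\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\D}{\mathsf D}
\newcommand{\V}{\mathsf V}
\newcommand{\mb}{\mathbf}
\renewcommand{\d}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}

\title{Global well-posedness and asymptotics for a Stokes wedge\\ with a moving contact point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider planar Stokes flow driven by surface tension in an unbounded wedge-like domain, with Navier slip and a fixed contact angle. Gnann, Kn\"upfer, Lam, Masmoudi and Sauer proved local well-posedness for small angles and small data subject to two compatibility conditions. We prove global well-posedness for every angle in $(0,\pi)$, without compatibility conditions and with a Lipschitz constant independent of time. The initial slope must vary slowly on a logarithmic scale and be close to the equilibrium slope below the slip length. It need not satisfy the contact angle condition, and the angle at infinity may be any other angle in $(0,\pi)$. Algebraically decaying perturbations relax at the optimal rate. If the two angles differ, the contact point moves like $t/\ln t$, with the coefficient given by the Cox--Voinov relation. We also determine the initial layer and, for acute angles, the logarithmic singularity of the pressure at every positive time. An example shows that global solutions in graph form need not exist for large data.
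\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem}

A contact line moving over a no-slip substrate would dissipate energy at an infinite rate \cite{HS}. Navier slip makes this rate finite, and it introduces a length into the problem. Matched asymptotics \cite{Voinov,Hocking,Cox} predict that, far above this length, the inclination $\alpha$ of the free surface at the distance $r$ from a contact point receding with speed $U$ satisfies
\begin{equation}\label{cox}
G(\alpha)\approx G(\theta)-U\ln r,\qquad G(\alpha):=\int_0^\alpha\frac{\omega-\sin\omega\cos\omega}{2\sin\omega}\d\omega .
\end{equation}
Here $\theta\in(0,\pi)$ is the contact angle, and viscosity, surface tension and slip length equal $1$. In an unbounded domain a disturbance reaches the distance $t$ in time $t$. A global theory must therefore control the flow across a number of scales that grows without bound.

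We study the model of \cite{GKLMS}. The fluid fills $\Omega_t=\{(x,y):y>0,\ x>X(y,t)\}$, and for $t>0$
\begin{equation}\label{system}
\begin{aligned}
\Delta\mb u-\nabla p=\mb 0,\qquad \nabla\cdot\mb u&=0&&\text{in }\Omega_t,\\
u_2=0,\qquad u_1&=\partial_yu_1&&\text{on }\{y=0\},\\
\mathbb T\mb n=-X_{yy}(1+X_y^2)^{-3/2}\mb n,\qquad X_t&=u_1-X_yu_2&&\text{on }\{x=X(y,t)\},\\
X_y(0,t)=\cot\theta,\qquad X(\cdot,0)&=X_0.
\end{aligned}
\end{equation}
The stress is $\mathbb T=2\mathcal S(\mb u)-pI$, with $\mathcal S$ the symmetric gradient, and $\mb n$ is the outward normal. We write $(r,\vartheta)$ for polar coordinates about the contact point and $U(t)=X_t(0,t)$ for its velocity.

\subsection{The main result}

Let $s=\ln y$, and let a prime denote $\partial_s$. The unknowns are the slope and the horizontal velocity of the surface,
\[
\phi(s,t)=\cot\alpha(s,t):=X_y(e^s,t),\qquad Q(s,t):=X_t(e^s,t),
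\]
and $\phi_0=\cot\alpha_0$ is the initial slope. Fix $\mu\in(0,1)$. For $j\in\mathbb Z$ put $I_j=(j-1,j+1)$, $|h|_{k,j}=\|h\|_{C^{k,\mu}(I_j)}$ and $|h|_k=\sup_j|h|_{k,j}$. We use the Banach spaces with norms
\[
\|h\|_A=\sup_{\R}|h|+|h'|_2,\qquad \|h\|_Y=\sup_{s\le0}|h|+|h'|_2,\qquad \|h\|_Z=\sup_{s\ge0}|h|+|h'|_2 .
\]
For a function of time with values in one of these spaces, $E$, let
\[
[h]_{t;E}=\sup_{t/2\le t_1\le t}\|h(t_1)\|_E+t^\mu\sup_{t/2\le t_1<t_2\le t}\frac{\|h(t_2)-h(t_1)\|_E}{(t_2-t_1)^\mu},
\qquad N(t)=[\phi-\cot\theta]_{t;Y}+[Q]_{t;Z}.
\]
A \emph{solution} on $(0,T]$ is a triple $(X,\mb u,p)$ with $X=X_0+\int_0^tX_t$ and $\sup_{t\le T}N(t)<\infty$ which, for each $t$, satisfies \eqref{system} classically and obeys
\begin{equation}\label{class}
r|\nabla\mb u|+r|p|\le C(t)\min\{1,r^\mu\}.
\end{equation}
It is global if it is a solution on every $(0,T]$.

\begin{theorem}[Main theorem]\label{main}
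Let $M\ge1$ and $\kappa\in(0,1)$. There is $\mu_0=\mu_0(M)>0$, and for $0<\mu\le\mu_0$ there are $\epsilon_*,\eta_*,C>0$ depending only on $M,\kappa,\mu$, with the following property. Suppose that
\begin{equation}\label{data}
|\cot\theta|\le M,\qquad \sup|\phi_0|\le M,\qquad \epsilon:=\|\phi_0-\cot\theta\|_Y\le\epsilon_* .
\end{equation}
\begin{enumerate}
\item (Existence) The system \eqref{system} has a global solution with $N(t)\le C\epsilon$ and $|X_y|\le M+C\epsilon$ for all $t$. The pair $(\phi,Q)$ is real analytic in $t>0$ with values in $A\times Z$. For $t>0$ the velocity is continuous at the contact point, where it equals $U\mb e_1$.

\item (Uniqueness, continuous dependence) On every $(0,T]$ it is the only solution with $N\le\eta_*$. The solutions for two data satisfying \eqref{data} with the same $\theta$ obey
\[
\sup_{t>0}\big(\|\phi(t)-\tilde\phi(t)\|_A+\|Q(t)-\tilde Q(t)\|_Z\big)\le C\|\phi_0-\tilde\phi_0\|_A .
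\]

\item (Large times) If $\alpha_0(s)\to\theta_\infty$ as $s\to\infty$, then
\begin{multline*}
\mathcal R(t):=\big|U(t)\ln t-G(\theta)+G(\theta_\infty)\big|\\
+\sup_{s\in\R}\Big|G(\alpha(s,t))-G(\theta)-\big(G(\theta_\infty)-G(\theta)\big)\min\Big\{1,\frac{s_+}{\ln t}\Big\}\Big|
\end{multline*}
tends to $0$ as $t\to\infty$. If $\mathcal D_\kappa:=\epsilon+\|e^{\kappa s}(\phi_0-\cot\theta_\infty)\|_{C^{3,\mu}([0,\infty))}$ is finite, then
\begin{equation}\label{rate}
\mathcal R(t)+N(t)\le C\Big(\frac{|\theta-\theta_\infty|}{\ln t}+\mathcal D_\kappa t^{-\kappa}\Big)\qquad(t\ge2).
\end{equation}

\item (Small times) If $\alpha_0(s)\to\theta_0$ as $s\to-\infty$, then
\[
\lim_{t\to0}\frac{U(t)}{\ln(1/t)}=\frac{\cos\theta_0-\cos\theta}{2\theta_0+\sin2\theta_0}.
\]

\item (The contact point) Let $\theta<\pi/2$ and $0<\beta<\min\{1,\pi/\theta-2\}$. For every $t>0$, as $r\to0$,
\begin{align*}
\mb u&=U\mb e_1+U(\partial_y\psi_*,-\partial_x\psi_*)+O(r^{1+\beta}),\qquad
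\psi_*:=\frac{r^2}4\Big(\frac{\theta-\vartheta}{\theta}-\frac{\sin2(\theta-\vartheta)}{\sin2\theta}\Big),\\
p&=-\frac U\theta\ln r+c_1(t)+O(r^\beta),\\
X_y&=\cot\theta-\frac{U}{\theta\sin^3\theta}\,y\ln y+c_2(t)y+O(y^{1+\beta}).
\end{align*}
\end{enumerate}
\end{theorem}

For $\theta_\infty=\theta$, the estimate \eqref{rate} gives
\begin{equation}\label{decay}
\sup_{y>0}|X_y(y,t)-\cot\theta|+|U(t)|\ln t\le C\mathcal D_\kappa t^{-\kappa}.
\end{equation}
The rate for the slope is optimal. Indeed, $|\phi-\phi_0|\le e^{-s}\int_0^tN\le C\mathcal D_\kappa t^{1-\kappa}e^{-s}$. If $\phi_0-\cot\theta$ is a nonzero multiple of $e^{-\kappa s}$ for $s\ge0$, evaluation at $e^s=Kt$ with $K$ large gives a matching lower bound.

The smallness hypothesis cannot simply be dropped.

\begin{proposition}[Large data]\label{large}
For every $\theta\in(0,\pi)$ there is a smooth $X_0$, with slope $\cot\theta$ for $y\le1$ and constant slope for $y\ge2$, for which \eqref{system} has no global solution.
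\end{proposition}

The example is a receding film, which cannot remain a graph over $y$. We make no claim about large solutions with more general free surfaces.

\subsection{Comments and related work}

The closest earlier result is \cite[Theorem~1.1]{GKLMS}. It requires $\theta$ to be small, the initial slope to equal $\cot\theta$ at $0$ and at infinity, and two nonlocal compatibility conditions. For data of small norm $\mathcal D$ it gives a solution up to a time $T$ of order $\mathcal D^{-2/9}$, with a Lipschitz constant of order $1+T$. Its authors expect that time weights would remove the compatibility conditions. They also expect algebraic decay, and note that their framework does not give a global theorem.

Their norm controls $e^{\kappa s}(\phi_0-\cot\theta)$ and $e^{-(1-\kappa)s}(\phi_0-\cot\theta)$ in $H^{9/2}(\R)$ for some $\kappa\in(1/4,1/2)$. By Sobolev embedding, $\mathcal D_\kappa\le C(\theta,\kappa,\mu)\mathcal D$. So every datum that is small in their norm, compatible or not, has a global solution satisfying \eqref{decay}. The expansions in (v), with their coefficients, were obtained in \cite{GKLMS} for small angles and almost every time. That paper also gives time regularity up to $t=0$, which is what its compatibility conditions are for, and which we do not assert.

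The condition \eqref{data} does not force the surface to be close to one wedge. If $\chi$ is a smooth step from $0$ to $1$ on $[0,1]$, then $\phi_0=\cot\theta+(\cot\theta_\infty-\cot\theta)\chi(s/L)$ is admissible for \emph{any} $\theta,\theta_\infty\in(0,\pi)$ once $L$ is large. Exact wedges of opening $\theta_0\ne\theta$ close to $\theta$ are admissible as well.

The relation \eqref{cox}, and its derivation from a slowly varying Huh--Scriven wedge, are due to Voinov \cite{Voinov} and Cox \cite{Cox}. Logarithmically slow motion in the limit of small slip is derived formally in \cite{RTE,KV}. For travelling waves of the thin-film equation the relation is proved in \cite{GGO,GW}. A tip velocity of order $\ln t$, as in (iv), was found by Billingham \cite{Billingham} by matched asymptotics for a free viscous wedge. Related rigorous work treats Darcy flow with a prescribed angle \cite{KM}, relaxation to a wedge for the thin-film equation \cite{Esselborn}, and Stokes flow in a bounded vessel with a dynamic angle \cite{GT}.

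\subsection{Method and structure of the paper}

In Section~\ref{setup} we integrate the stress balance once along the surface. The result is a single equation, $\cos\theta-\cos\alpha=\F[\phi]Q$, which contains the contact angle condition. Since the surface is parametrised by its height, horizontal translations cause no strain, whatever the profile.

Section~\ref{linear} proves a resolvent estimate that is uniform over all slowly varying profiles and down to $\lambda=0$. As in \cite{GKLMS}, we combine a Laplace transform with the Lax--Milgram theorem. Our small parameter, however, is the exponent of the weight, so the angle is unrestricted. H\"older norms weighted in time, a standard device of parabolic theory \cite{Lunardi}, replace the compatibility conditions.

The operator $\F[\phi]$ depends on $\phi$ in the norm $A$, whereas the linear theory controls only the norm $Y$. Passing from one to the other would cost a factor $\ln t$. Section~\ref{intermediate} removes this loss by proving \eqref{cox} as an a priori estimate. Section~\ref{nonlinear} then compares the solution with an explicit profile. We allow complex data throughout, so that Lipschitz dependence follows from Cauchy's estimate.

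\section{The problem and its reformulation}\label{setup}

Constants may depend on $M,\mu,\kappa$. Those in the coercivity estimates depend on $M$ only. We fix a smooth $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$ and $0\le\chi'\le2$. Let $\PP_\eta$ be the open convex set of complex-valued $\phi\in A$ with
\[
\|\phi-\cot\theta\|_Y<\eta,\qquad \sup_s\operatorname{dist}(\phi(s),[-M,M])<\eta .
\]
A \emph{weight} is a function $w>0$ with $|\ln w(s_1)-\ln w(s_2)|\le\mu|s_1-s_2|$. We put
\[
\|h\|_{Y,w}=\sup_{s\le0}\frac{|h|}{w}+\sup_j\frac{|h'|_{2,j}}{w(j)},\qquad
\|h\|_{Z,w}=\sup_{s\ge0}\frac{|h|}{w}+\sup_j\frac{|h'|_{2,j}}{w(j)}.
\]

\subsection{Fixed domain transformation}

Let $\phi\in\PP_{\eta_0}$ with $\eta_0$ small, and put
\[
\xi=(1+\partial_s)^{-1}\phi:=\int_{-\infty}^se^{\sigma-s}\phi(\sigma)\d\sigma\in C^{4,\mu}(\R).
\]
For real $\phi$, place the contact point at the origin, so that $X=y\,\xi(\ln y)$. The map
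\[
S:=\R\times(0,1)\ni(s,z)\longmapsto e^s\big(1-z+z\xi(s),\,z\big)
\]
is a diffeomorphism onto the fluid domain. Its Jacobian is $e^{2s}(1+z\xi')$, and $r$ is comparable to $e^s$. Write $\mb u=(\psi_y,-\psi_x)$ and $\psi=e^sf(s,z)$. All functions $f$ below lie in $H^2_{\rm loc}(\bar S)$ and vanish at $z=0$. We call $\Phi=f(\cdot,1)$ the \emph{trace} of $f$ and $Q=\Phi+\Phi'$ its \emph{flux}, and we use $\tilde\Phi,\tilde Q$ for those of $\tilde f$. The flux equals $u_1-X_yu_2$, and $f=z$ represents $\mb u=\mb e_1$.

The dissipation $2\int|\mathcal S(\mb u)|^2+\int_{y=0}|u_1|^2$ is the quadratic form of
\[
a(f,\tilde f)=\int_S\D f\cdot\D\bar{\tilde f}\d s\d z+\int_\R e^sf_z\bar{\tilde f}_z\big|_{z=0}\d s,\qquad
\D f:=e^s\sqrt{1+z\xi'}\,(2\psi_{xy},\psi_{yy}-\psi_{xx}).
\]
In the variables $(s,z)$, the coefficients of $\D$ are analytic functions of $z,\xi,\xi',\xi''$. This defines $a$ for complex $\phi$ as well, and always
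\[
\D z=0 .
\]
Let $\|f\|_j^2$ be the part of $a(f,f)$ over $S_j=I_j\times(0,1)$, formed with $\Re\phi$. Let $\Phi_j$ be the mean of $\Phi$ over $I_j$.

\begin{lemma}[Korn's inequality]\label{korn}
We have $\|f-\Phi_jz\|_{H^2(S_j)}\le C\|f\|_j$. If $j\ge-3$ or $\Phi=0$, then $\|f\|_{H^2(S_j)}\le C\|f\|_j$. For $j\le0$ we have $|\Phi_j|\le C\sum_{j\le i\le0}\|f\|_i$.
\end{lemma}

\begin{proof}
After rescaling by $e^{-j}$, the images of the $S_j$ are uniformly Lipschitz. By Korn's second inequality, $\mb u$ is there within $C\|\mathcal S(\mb u)\|_{L^2}$ of a rigid motion in $H^1$. Since $u_2=0$ on the substrate, we may take this motion to be a multiple of $\mb e_1$. The trace theorem allows the multiple to be $\Phi_j$. For $j\ge-3$ the slip term controls it. Comparing overlapping intervals gives the last bound.
\end{proof}

A \emph{test function} is a smooth $\tilde f$ that vanishes for large $s$ and is a multiple of $z$ for large $-s$. For these put $\langle g,\tilde f\rangle=\int g\bar{\tilde Q}'\d s$. Then
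\begin{equation}\label{pairing}
\langle g,\tilde f\rangle=\int(1-\chi)g\,\bar{\tilde Q}'-\int(\chi g)'\,\bar{\tilde Q},\qquad
|\langle g,\tilde f\rangle|\le C\|g\|_{Y,w}\sum_jw(j)\|\tilde f\|_j .
\end{equation}
The bound follows from a partition of unity, since Lemma~\ref{korn} controls $\tilde Q'$ in $H^{-1}(I_j)$ and, for $j\ge0$, $\tilde Q$ in $L^2(I_j)$. Test functions are dense for the norm $\sum w(j)\|\tilde f\|_j$. To see this, cut off $\tilde f$ on the right and $\tilde f-\tilde\Phi_{-n}z$ near $s=-n$; the additional slip term is $O(e^{(\mu-1/2)n})$. We use the formula in \eqref{pairing} whenever it converges.

\subsection{The force operator}

\begin{proposition}[The force operator]\label{force}
If $\mu\le\mu_0(M)$ and $\eta_0$ is small, the following holds for $\phi\in\PP_{\eta_0}$, every weight $w$ and $\|Q\|_{Z,w}\le1$.
\begin{enumerate}
\item There is a unique $f_Q$ with flux $Q$ and $\|f_Q\|_j=O(e^{\mu|j|})$ such that $a(f_Q,\tilde f)=0$ for all test functions with zero trace. It satisfies $\|f_Q\|_j\le Cw(j)$.
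\item There is a function $\F[\phi]Q$ with $\|\F[\phi]Q\|_{Y,w}\le C$ such that
\begin{equation}\label{green}
a(f_Q,\tilde f)=\langle\F[\phi]Q,\tilde f\rangle\qquad\text{whenever}\quad\sum_jw(j)\|\tilde f\|_j<\infty .
\end{equation}
The map $\F:\PP_{\eta_0}\to\mathcal L(Z,Y)$ is bounded and holomorphic.
\item For real $\phi$, the function $f_Q$ represents a classical Stokes flow with Navier slip and with zero tangential stress on the surface. It satisfies $r|\nabla\mb u|+r|p|\le Cw(\ln r)$ and $(\F[\phi]Q)'=y\,\mb n\cdot\mathbb T\mb n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\mu_1>0$ be small, depending on $M$, and let $\mu_0=\mu_1/4$. Consider bounded smooth $\rho>0$ with
\begin{equation}\label{rho}
|\rho'|+|\rho''|\le10\mu_1\rho,\qquad\text{for example}\qquad\rho_j(s)=\exp\big(-\mu_1\sqrt{1+(s-j)^2}\big).
\end{equation}
If $f$ has zero trace, Lemma~\ref{korn} shows that the commutator of $\D$ with $\rho$ and the imaginary part of $\phi$ cause relative errors $O(\mu_1+\eta_0)$. Hence
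\[
\sum_i\rho(i)\|f\|_i^2\le C|a(f,\rho f)|
\]
whenever the sum is finite. Let $\mathsf L$ be a conjugate linear functional with $|\mathsf L\tilde f|\le\sum w(i)\|\tilde f\|_i$. Cut it off in $s$ and solve $a(f,\cdot)=\mathsf L$ among functions with zero trace by the Lax--Milgram theorem. The choice $\rho=\rho_j$ gives
\begin{equation}\label{dirichlet}
\|f\|_j^2\le C\sum_i\rho_j(i)w(i)^2\le Cw(j)^2 .
\end{equation}
So the cut-off can be removed. The same inequality gives uniqueness under the growth condition.

To prescribe the flux, let $\Phi=(1+\partial_s)^{-1}Q$. By Lemma~\ref{korn}, no other trace with this flux meets the growth condition. Put $f^\sharp=\Phi\cdot((1-\chi)z+\chi z^2)$. For $s\le0$, $\D f^\sharp$ contains only derivatives of $\Phi$, and $e^{s/2}|\Phi|\le Cw$. For $s\ge1$ the slip term vanishes. Thus $\|f^\sharp\|_j\le Cw(j)$, and we take $f_Q=f^\sharp+f$ with $\mathsf L=-a(f^\sharp,\cdot)$.

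(ii) Near $z=1$, the function $f_Q$ solves the transformed biharmonic equation with prescribed trace and zero tangential stress. This problem is elliptic in the sense of \cite{ADN}, also after a small complex perturbation. Its Schauder estimate gives
\[
\|f_Q-\Phi_jz\|_{C^{4,\mu}(I_j\times[1/2,1])}\le Cw(j).
\]
For compactly supported $\tilde f$, Green's formula reads
\begin{equation}\label{boundaryop}
a(f_Q,\tilde f)=-\int(\mathsf Pf_Q)\,\bar{\tilde\Phi}\d s,
\end{equation}
where $\mathsf P$ is a boundary operator of third order with $C^{1,\mu}$ coefficients and $\mathsf Pz=0$. Define
\begin{equation}\label{Fprime}
(\F Q)'(s)=\int_s^\infty e^{s-\sigma}(\mathsf Pf_Q)(\sigma)\d\sigma .
\end{equation}
Then $|(\F Q)'|_{2,j}\le Cw(j)$, and \eqref{green} holds for compactly supported $\tilde f$. These have codimension one among the test functions. We choose the constant of integration so that \eqref{green} holds for all test functions. For $j\le0$ take $\tilde f=(1-\chi(s-j))z$. Then $\tilde Q'$ is supported in $[j,j+1]$ and has integral $-1$, while
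\[
|a(f_Q,\tilde f)|\le Cw(j)+C\sum_{i\le j}e^{i/2}w(i)\le Cw(j).
\]
This bounds $\F Q$ on $I_j$, and \eqref{green} follows by density.

For fixed $Q\in Z$, the solutions with cut-off $\mathsf L$ are holomorphic in $\phi$. They converge in $H^2_{\rm loc}$ uniformly in $\phi$, by \eqref{dirichlet} with $w=e^{\mu|s|}$. In view of the uniform Schauder bound, $(\F[\phi]Q)(s)$ is holomorphic in $\phi$ for each $s$. Cauchy's formula and the uniform bound give holomorphy in operator norm.

(iii) It remains to estimate $f_Q$ near the substrate. For $j\le0$ we apply Schauder estimates to $f_Q-\Phi_jz$; the boundary datum is of size $e^j|\Phi_j|\le Cw(j)$. For $j\ge0$, rescaling gives $\Delta^2\psi=0$ near a flat boundary, with $\psi=0$ and $\psi_{yy}=e^j\psi_y$ on it. The slip term has the good sign, so Caccioppoli's inequality bounds all tangential derivatives of $\psi$ in $H^2$, uniformly in $j$. The equation then bounds the normal derivatives. Thus $r|\nabla\mb u|+r^2|\nabla p|\le Cw(\ln r)$, and we normalise $p$ to vanish at infinity.

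The Stokes equations give $a(f_Q,\tilde f)=-\int y(\mb n\cdot\mathbb T\mb n)\bar{\tilde Q}\d s$ for compactly supported $\tilde f$. So $y\,\mb n\cdot\mathbb T\mb n-(\F Q)'$ is a multiple of $e^s$. Being $O(w)$, it vanishes.
\end{proof}

\begin{lemma}[The force of a translation]\label{translation}
For $\phi=\cot\alpha\in\PP_{\eta_0}$ let $E[\phi]=1+G'(\alpha)(\F[\phi]1)'/\sin\alpha$. Then, for $s\ge0$,
\begin{equation}\label{Ebound}
|E[\phi](s)|\le C(|\phi'|_2+e^{-\mu s}).
\end{equation}
If $\phi_1,\phi_2\in\PP_{\eta_0/2}$ and $|\phi_1'|_2,|\phi_2'|_2\le N\le1$, then
\begin{equation}\label{Ediff}
|E[\phi_2](s)-E[\phi_1](s)|\le C(N+e^{-\mu s})\sup|\phi_2-\phi_1|+C|\phi_2'-\phi_1'|_2 .
\end{equation}
\end{lemma}

\begin{proof}
In the exact wedge of opening $\omega$, the flow of Huh and Scriven is
\[
\psi=\frac{r}{G'(\omega)}\int_0^\vartheta\sin(\vartheta-\sigma)\sin(\omega-\sigma)\d\sigma,\qquad p=\frac{\cos(\omega-\vartheta)}{G'(\omega)\,r}.
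\]
It satisfies no slip on the substrate. On the surface $\psi=y$, the tangential stress vanishes, and $y\,\mb n\cdot\mathbb T\mb n=-\sin\omega/G'(\omega)$. In the strip it is a function $h(z;\cot\omega)$, analytic in both arguments, so these identities extend to nearby complex $\omega$.

The function $f^\flat=h(z;\xi(s))$ has trace $1$. It satisfies the bulk equation and the tangential stress condition up to errors $O(|\phi'|_2)$ in $C^{0,\mu}$ and $C^{2,\mu}$. On the substrate, Green's formula leaves a term $\int O(1)\bar{\tilde f}_z\d s$, whose part over $I_j$ is at most $C\min\{1,e^{-j/2}\}\|\tilde f\|_j$ if $\tilde\Phi=0$. Apply \eqref{dirichlet} and the Schauder estimate to $f_1-f^\flat$, with the weight $w=|\phi'|_2+\min\{1,e^{-\mu s}\}$. Since $\phi-\xi=\xi'$, we get $\mathsf Pf_1=-\sin\alpha/G'(\alpha)+O(w)$. Now \eqref{Fprime} gives \eqref{Ebound}.

For \eqref{Ediff} fix $s$, put $b=N+e^{-\mu s}$, and let $\phi$ lie on the segment from $\phi_1$ to $\phi_2$. If $\sup|\varphi|+b^{-1}|\varphi'|_2\le1$, then $|E[\phi+\lambda\varphi](s)|\le Cb$ for complex $|\lambda|\le\eta_0/8$. By Cauchy's estimate the derivative at $\lambda=0$ is at most $Cb$. Integrate along the segment.
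\end{proof}

\subsection{The equation for the slope}

Put $c(\phi)=\cos\theta-\phi/\sqrt{1+\phi^2}=\cos\theta-\cos\alpha$. Its derivative in $\phi$ is $-k(\phi)$, where $k(\phi)=(1+\phi^2)^{-3/2}$. We shall solve
\begin{equation}\label{reduced}
c(\phi)=\F[\phi]Q,\qquad e^s(\phi(t)-\phi_0)=\int_0^tQ' .
\end{equation}
The second equation alone forces $Q'$ to decay at the contact point. Let $t_1\in[t/2,t]$ and $0<\tau\le t/4$, and choose $t_2\in[t/2,t]$ with $|t_2-t_1|=\tau$. Comparing $Q'(t_1)$ with its mean between $t_1$ and $t_2$ gives
\begin{equation}\label{interp}
|Q'(t_1)|_{2,j}\le Ce^j\tau^{-1}|\phi(t_2)-\phi(t_1)|_{2,j}+N(t)(\tau/t)^\mu .
\end{equation}
For $\tau>t/4$ we trivially have $|Q'(t_1)|_{2,j}\le CN(t)(\tau/t)^\mu$. The choice $\tau=e^j$ yields
\begin{equation}\label{Qdecay}
|Q'(t)|_{2,j}\le CN(t)(e^j/t)^\mu\qquad(j\le0).
\end{equation}
Hence $Q(-\infty,t)$ exists and $|Q|\le CN(t)(1+\ln_+(1/t))$. By dominated convergence, $U=Q(-\infty,t)$.

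\begin{lemma}[Equivalence]\label{equiv}
Let $\phi(t)\in\PP_{\eta_0}$ be real and $\sup_{t\le T}N(t)<\infty$. Then $X=X_0+\int_0^tQ$ belongs to a solution of \eqref{system} if and only if \eqref{reduced} holds. In that case $X$ determines $(\mb u,p)$, and $\mb u\to U\mb e_1$ at the contact point.
\end{lemma}

\begin{proof}
By \eqref{Qdecay}, Proposition~\ref{force} applies with $w=\min\{1,e^{\mu s}\}$. So $f_Q$ satisfies \eqref{class}, $f_Q-Uz\to0$ and $\F Q\to0$ as $s\to-\infty$. Conversely, for any solution \eqref{class} and the slip condition give $\sup_j\|f\|_j<\infty$, so that $f=f_Q$. The normal stress balance is $c(\phi)'=(\F Q)'$, and the contact angle condition is $c(\phi)\to0$ as $s\to-\infty$. Together they say $c(\phi)=\F Q$.
\end{proof}

\section{Existence for the linearised system}\label{linear}

Fix a real $\phi_*\in\PP_{\eta_0}$, and write $k_*=k(\phi_*)$ and $\F_*=\F[\phi_*]$. The linear system is
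\begin{equation}\label{lin}
k_*\zeta+\F_*Q=g,\qquad e^s\zeta(t)=\int_0^tQ',
\end{equation}
and its Laplace transform is
\begin{equation}\label{res}
\lambda^{-1}k_*e^{-s}Q'+\F_*Q=g .
\end{equation}
Throughout, $\lambda\ne0$, $|\arg\lambda|\le3\pi/4$ and $L=\ln_+(1/|\lambda|)$. No constant depends on $\lambda$ or $\phi_*$. The form of \eqref{res} and its weighted energy are
\begin{align*}
B_\lambda(f,\tilde f)&=a(f,\tilde f)+\lambda^{-1}\int k_*e^{-s}Q'\bar{\tilde Q}',\\
\E_\rho(f)&=\int_S\rho|\D f|^2+\int\rho e^s|f_z(s,0)|^2+|\lambda|^{-1}\int\rho k_*e^{-s}|Q'|^2 .
\end{align*}
By Lemma~\ref{korn}, $\mathcal H=\{f:\E_1(f)<\infty\}$ is a Hilbert space. Since $|x_1+x_2e^{-i\arg\lambda}|\ge C^{-1}(x_1+x_2)$ for $x_1,x_2\ge0$, the form $B_\lambda$ is coercive on it.

\subsection{The test functions}

Below the slip length the energy hardly controls translations, so we cannot simply test with $\rho f$. Let $\varrho$ be a mollifier supported in $(-1,1)$, and put
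\[
m=(1-\chi)\,(\varrho*\Phi),\qquad \V_\rho f=\rho f+z\int_s^\infty\rho'm .
\]
If $\rho$ is constant on $(-\infty,1]$, then $\V_\rho f=\rho f$.

\begin{lemma}[Weighted coercivity]\label{coercive}
Let $\mu_1=\mu_1(M)$ be small. Let $\rho$ satisfy \eqref{rho}, and if $|\lambda|<1$ let it be constant on $(-\infty,L+2]$. If $\sup_j\|f\|_j+\E_\rho(f)<\infty$, then
\[
\E_\rho(f)\le C|B_\lambda(f,\V_\rho f)|,\qquad \E_{1/\rho}(\V_\rho f)\le C\E_\rho(f).
\]
\end{lemma}

\begin{proof}
Let $\tilde f=\V_\rho f$. It suffices to show that the three differences
\[
\D\tilde f-\rho\D f,\qquad(\tilde f_z-\rho f_z)|_{z=0},\qquad\tilde Q'-\rho Q'
\]
are at most $C\mu_1\E_\rho(f)^{1/2}$ in the respective norms occurring in $\E_{1/\rho}$. Put $\|f\|_j^*=\sum_{|i-j|\le2}\|f\|_i$. Lemma~\ref{korn} gives
\begin{equation}\label{mbound}
\|f-mz\|_{H^2(S_j)}+\sup_{I_j}|m'|\le C\|f\|_j^* .
\end{equation}

\emph{The bulk.} We have $\tilde f=\rho(f-mz)+\tilde mz$ with $\tilde m'=\rho m'$. Since $\D z=0$, the expression $\D(\tilde mz)$ involves only $\tilde m'$ and $\tilde m''$. Thus $\|\D\tilde f-\rho\D f\|_{L^2(S_j)}\le C\mu_1\rho(j)\|f\|_j^*$.

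\emph{The substrate.} The difference is $\int_s^\infty\rho'm$, which vanishes for $s\ge1$. On $[s,1]$ we have $|m|\le C\sum_{s-3\le i\le3}\|f\|_i$. Hence, for small $\mu_1$,
\[
\Big|\int_s^\infty\rho'm\Big|\le C\mu_1e^{|s|/4}\rho(s)^{1/2}\E_\rho(f)^{1/2},
\]
and $e^se^{|s|/2}$ is integrable on $(-\infty,1)$.

\emph{The surface.} From $\tilde\Phi'=\rho\Phi'+\rho'(\Phi-m)$ we get
\[
\tilde Q'-\rho Q'=\rho'\Phi'+(1+\partial_s)\big(\rho'(\Phi-m)\big).
\]
For $j\ge0$ its norm in $L^2(I_j)$ is at most $C\mu_1\rho(j)\|f\|_j^*$, and $|\lambda|^{-1}e^{-s}\le C$ wherever it is nonzero. For $j\le-1$ the norm is at most $C\mu_1\rho(j)\|\Phi'\|_{L^2(j-2,j+2)}$. Since $\Phi'=(1+\partial_s)^{-1}Q'$, Young's inequality for convolutions gives $\int\rho e^{-s}|\Phi'|^2\le C\int\rho e^{-s}|Q'|^2$.
\end{proof}

\subsection{Local regularity}

\begin{lemma}[Schauder estimate with a parameter]\label{schauder}
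Suppose that $Q'\in L^2_{\rm loc}$ and $B_\lambda(f,\tilde f)=\langle g,\tilde f\rangle$ for all compactly supported test functions. Then $|Q'|_{2,j}\le C(|g'|_2+\|f\|_j^*)$.
\end{lemma}

\begin{proof}
Near $z=1$, the function $f$ satisfies the biharmonic equation, the tangential stress condition and, as in \eqref{boundaryop},
\begin{equation}\label{wentzell}
(1-\partial_s)\partial_s(\lambda^{-1}k_*e^{-s}Q')+\mathsf Pf=(1-\partial_s)g' .
\end{equation}
None of these changes if we subtract $\Phi_jz$, after which $f$ is bounded in $H^2$ by $C\|f\|_j^*$ near $S_j$. Equation \eqref{wentzell} expresses four derivatives of $\Phi$ through three derivatives of $f$. Alternating it with elliptic regularity for prescribed trace gains one derivative at each pass, until $f\in C^{4,\mu}$ and $\Phi\in C^{5,\mu}$ locally. It remains to prove a bound independent of $\lambda$.

Freezing the principal coefficients at a boundary point leads, after a linear change of variables, to the problem in $\{y<0\}$
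\[
\Delta^2\psi=h_0,\qquad(\psi_{yy}-\psi_{xx})|_{y=0}=h_1,\qquad
\partial_x^4\Phi-\Lambda(\psi_{yyy}+3\psi_{xxy})|_{y=0}=h_2 .
\]
Here $\Phi=\psi|_{y=0}$, $\arg\Lambda=\arg\lambda$ and $|\Lambda|\sim|\lambda|e^j$. Let $\psi$ be supported in the unit half-disc, and let $[\cdot]_{l,\mu}$ denote H\"older seminorms. For $h_0=h_1=0$, the solution with trace $\Phi$ has Fourier transform $(1-|\nu|y)e^{|\nu|y}\hat\Phi(\nu)$. Subtracting it and using the half-space estimate of \cite{ADN}, we obtain
\[
\big[(|\partial_x|+2\Lambda)|\partial_x|^3\Phi\big]_{1,\mu}\le[h_2]_{1,\mu}+C|\Lambda|\big([h_0]_{0,\mu}+[h_1]_{2,\mu}\big).
\]
The symbols $|\nu|/(|\nu|+2\Lambda)$ and $\Lambda\operatorname{sgn}\nu/(|\nu|+2\Lambda)$ satisfy Mikhlin's conditions of every order, uniformly in the sector. So they act boundedly on H\"older seminorms, and the right-hand side controls $[\Phi]_{5,\mu}+|\Lambda|[\Phi]_{4,\mu}$. With $b=(1+|\Lambda|)^{-1}$ and the compact support, this gives
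\[
\|\psi\|_{C^{4,\mu}}+b\|\Phi\|_{C^{5,\mu}}\le C\big(\|h_0\|_{C^{0,\mu}}+\|h_1\|_{C^{2,\mu}}+b\|h_2\|_{C^{1,\mu}}\big).
\]
On a small half-disc, the oscillation of the principal coefficients contributes a small multiple of the left-hand side. Lower-order terms and cut-offs contribute $C(\|\psi\|_{C^4}+b\|\Phi\|_{C^5})$. These are absorbed by interpolation on nested half-discs, uniformly in $b\le1$. Finally, $g'$ enters with the factor $b|\Lambda|\le1$.
\end{proof}

\subsection{Solution of the linearised system}

\begin{proposition}[The resolvent]\label{resolvent}
For every $g\in Y$, equation \eqref{res} has a unique solution $Q=R(\lambda)g\in Z$. We have $\|R(\lambda)\|_{Y\to Z}\le C$, and $R$ is holomorphic in the open sector.
\end{proposition}

\begin{proof}
Let $\|g\|_Y\le1$. Suppose first that $g$ vanishes near $-\infty$ and is constant near $+\infty$. The Lax--Milgram theorem gives $f\in\mathcal H$ with $B_\lambda(f,\cdot)=\langle g,\cdot\rangle$. We claim that
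\begin{equation}\label{uniform}
\sup_j\|f\|_j\le C .
\end{equation}

\emph{Step 1: $|\lambda|\ge1$.} Take $\rho=\rho_j$. By Lemma~\ref{coercive} and \eqref{pairing},
\[
\E_\rho(f)\le C\sum_i\|\V_\rho f\|_i\le C\Big(\sum_i\rho(i)\Big)^{1/2}\E_\rho(f)^{1/2},
\]
which is \eqref{uniform}.

\emph{Step 2: $|\lambda|<1$.} For $j\ge L+2$ take $\rho(s)=\rho_j\big(L+2+\int_{-\infty}^{s-L-2}\chi\big)$. By the Cauchy--Schwarz inequality, for any $\tilde f$ and $s\le L+2$,
\begin{equation}\label{hardy}
\int_{-\infty}^s|\tilde Q'|\le Ce^{(s-L)/2}\Big(|\lambda|^{-1}\int_{-\infty}^{L+2}e^{-\sigma}|\tilde Q'|^2\d\sigma\Big)^{1/2}.
\end{equation}
Since $\rho\le1$ and $\sum_{i\ge L+2}\rho(i)\le C$, the formula in \eqref{pairing} gives
\begin{equation}\label{lowfreq}
|\langle g,\tilde f\rangle|\le C\E_{1/\rho}(\tilde f)^{1/2}+C\int_0^{L+2}|\tilde Q| .
\end{equation}
The last integral is at most $C(1+L)^{1/2}\E_{1/\rho}(\tilde f)^{1/2}$. So $\E_\rho(f)\le C(1+L)$ by Lemma~\ref{coercive}. For the smallest $j$ we have $\rho\sim1$ on $(-\infty,L+2]$. With $Q_-=Q(-\infty)$ and \eqref{hardy},
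\[
(L+2)|Q_-|^2\le2\int_0^{L+2}|Q|^2+2\int_0^{L+2}|Q-Q_-|^2\le C(1+L).
\]
Thus $|Q_-|\le C$: the two logarithms cancel.

Now put $f^\circ=f-Q_-f_1$. Proposition~\ref{force} applies to $f_1$ with $w=\min\{1,e^{\mu s}\}$. Hence $\rho f^\circ\in\mathcal H$ and
\[
B_\lambda(f^\circ,\rho f^\circ)=\langle g-Q_-\F_*1,\rho f^\circ\rangle .
\]
The flux of $\rho f^\circ$ vanishes at $-\infty$, so \eqref{hardy} bounds the last term of \eqref{lowfreq} without the factor $(1+L)^{1/2}$. We obtain $\E_\rho(f^\circ)\le C$ for every $j\ge L+2$, and \eqref{uniform} follows.

\emph{Step 3: existence.} For general $g$, cut off $g$ on the left and $g'$ on the right, and pass to a weak limit. It satisfies \eqref{uniform} and the variational identity for all test functions. Lemmas~\ref{schauder} and \ref{korn} give $\|Q\|_Z\le C$, and $f=f_Q$ by Proposition~\ref{force}(i). By \eqref{green}, the difference of the two sides of \eqref{res} is orthogonal to $(1+\partial_s)\tilde\Phi'$, where $\tilde\Phi'\in C_c^\infty$ is arbitrary. It is therefore a multiple of $e^s$. It grows at most linearly as $s\to\infty$, so it vanishes.

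\emph{Step 4: uniqueness.} If $Q\in Z$ solves \eqref{res} with $g=0$, then $|Q'|_{2,j}=O(e^j)$ as $j\to-\infty$. So \eqref{green} holds with $w=\min\{1,e^{\mu s}\}$. With $\rho$ as in Step 2 we get $B_\lambda(f_Q,\rho f_Q)=0$, and $f_Q=0$ by Lemma~\ref{coercive}. Finally, $R(\lambda)$ is the inverse of a holomorphic family of isomorphisms from $\{Q\in Z:k_*e^{-s}Q'\in Y\}$ onto $Y$.
\end{proof}

\begin{proposition}[The linear system in time]\label{time}
Let $0\le\nu<1$ and $\sup_{t\le T}[g]_{t;Y}<\infty$. Then \eqref{lin} has a unique solution with $Q:(0,T]\to Z$ bounded and continuous. For $t_0\le T$,
\[
[k_*\zeta]_{t_0;Y}+[Q]_{t_0;Z}\le C_\nu\sup_{t\le t_0}(t/t_0)^\nu[g]_{t;Y}.
\]
\end{proposition}

\begin{proof}
Let $K(t)=\frac1{2\pi i}\int e^{\lambda t}R(\lambda)\lambda^{-1}\d\lambda$, along the rays $\arg\lambda=\pm2\pi/3$ joined by an arc of radius $1/t$. Then $\|\partial_t^lK\|\le C_lt^{-l}$, and $K$ has Laplace transform $R(\lambda)/\lambda$. Extend $g$ as a constant beyond $T$ and put
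\[
Q(t)=\partial_t(K*g)(t)=K(t)g(t)+\int_0^t\partial_tK(\tau)\big(g(t-\tau)-g(t)\big)\d\tau .
\]
Taking Laplace transforms shows that \eqref{lin} holds.

The bounds on $K$ are invariant under rescaling time, so we may take $t_0=1$. Split $g=g_1+g_2$ by a smooth cut-off, with $g_1=0$ for $t\ge1/4$ and $g_2=0$ for $t\le1/8$. The norm of $g_1$ in $L^1(Y)$ is controlled because $\nu<1$, and this bounds its contribution in $C^1([1/2,1];Z)$. The function $g_2$, extended by zero, is controlled in $C^\mu((-\infty,1];Y)$. Its contribution is
\[
K(1)g_2(t)+\int_0^1\partial_tK(\tau)\big(g_2(t-\tau)-g_2(t)\big)\d\tau .
\]
For an increment $h$ in $t$, the part $\tau<h$ is $O(h^\mu)$. After a shift of $\tau$ the rest is $O\big(h^\mu+h\int_h^1\tau^{\mu-2}\d\tau\big)$, by the bounds on $K$, $\partial_tK$ and $\partial_t^2K$. This estimates $Q$, and $k_*\zeta=g-\F_*Q$.

For uniqueness let $g=0$ and $T_1<T$. Multiply $\int_0^tQ$ by a cut-off equal to $1$ on $[0,T_1]$ and $0$ near $T$. The product $H$ has a time derivative that solves \eqref{lin} on $(0,\infty)$ with a forcing $\tilde g$ vanishing on $(0,T_1]$. By Proposition~\ref{resolvent}, $H=K*\tilde g$, so $H=0$ on $[0,T_1]$.
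\end{proof}

\section{The intermediate region and improved estimates}\label{intermediate}

The next estimate concerns the nonlinear equation. It controls the change of the slope uniformly in $s$, which the norm $Y$ does not do. We write $\G(\phi)=G(\alpha)-G(\theta)$. This function is holomorphic and bi-Lipschitz on a complex neighbourhood of $[-M,M]$.

\begin{proposition}[The Cox--Voinov estimate]\label{CV}
There is $\eta_1>0$ with the following property. Suppose that \eqref{reduced} holds and $\phi\in\PP_{\eta_1}$ on $[t/2,t]$, and that $N(t)\le\eta_1$. Then
\begin{equation}\label{osc}
h:=t^\mu\sup_{t/2\le t_1<t_2\le t}\frac{\sup_s|\phi(s,t_2)-\phi(s,t_1)|}{(t_2-t_1)^\mu}\le CN(t),
\end{equation}
and
\begin{equation}\label{CVest}
|\G(\phi(s,t))+U(t)s|\le CN(t)\qquad\text{for}\quad0\le s\le\ln t .
\end{equation}
\end{proposition}

\begin{proof}
Write $N=N(t)$. The number $h$ is finite, by the norm $Y$ for $s\le0$ and by $\phi_t=e^{-s}Q'$ for $s\ge0$.

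\emph{Step 1: the surface moves almost rigidly.} Let $K\ge1$ be a number to be chosen, and put $b=K^{\mu-1}h+K^\mu N$. Use \eqref{interp} first with $\tau=Ke^j$, and then with $\tau=(te^j)^{1/2}$ and the boundedness of $\phi$. On $[t/2,t]$ this gives
\begin{equation}\label{rigid}
|Q'|_{2,j}\le C\min\big\{b(e^j/t)^\mu,\ (e^j/t)^{\mu/2}\big\}\qquad(j\in\mathbb Z),
\end{equation}
with $C$ independent of $K$. Let $V=Q|_{s=0}$, so that $|V|\le N$. Differentiate $c(\phi)=V\F1+\F(Q-V)$ in $s$ and multiply by $G'(\alpha)/\sin\alpha$. We get
\begin{equation}\label{ode}
\G(\phi)'=-V(1-E[\phi])+R_0,\qquad|R_0|\le C\min\big\{b(e^s/t)^\mu,\ (e^s/t)^{\mu/2}\big\}.
\end{equation}
The bound on $R_0$ is Proposition~\ref{force} for $Q-V$, with the two weights in \eqref{rigid}.

Put $J(s)=\int_0^s(1-E[\phi])$. By \eqref{Ebound},
\begin{equation}\label{J}
|J(s)-s|\le C(1+Ns)\qquad(s\ge0).
\end{equation}
For small $\eta_1$ there is thus a constant $\ell_0$ such that $|J(s)-s|\le\ell/2$ whenever $0\le s\le\ell$ and $\ell\ge\ell_0$. If $\ln t\ge\ell_0$, we integrate \eqref{ode} over $[0,\ln t]$, using the second bound on $R_0$ and the boundedness of $\G$. In all cases this gives
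\begin{equation}\label{Vlog}
|V|\ln_+t\le C .
\end{equation}

\emph{Step 2: differences in time.} Let $\delta$ denote the difference between the times $t_2$ and $t_1$. Put $\tau=t_2-t_1$, $\ell=\ln\tau$ and $\varsigma=(\tau/t)^\mu$. For $s\le\ell_0$ we have $|\delta\phi|\le CN\varsigma$. For $s\ge\ell$, \eqref{rigid} gives
\begin{equation}\label{outer}
|\delta\phi|\le C\tau e^{-s}b(e^s/t)^\mu\le Cb\varsigma .
\end{equation}
It remains to treat $0\le s\le\ell$ when $\ell\ge\ell_0$. By \eqref{ode},
\[
\delta\G(s)=\delta\G(0)-J(s,t_2)\,\delta V+V(t_1)\int_0^s\delta E+\int_0^s\delta R_0 .
\]
The first and last terms on the right are $O(b\varsigma)$. By \eqref{Ediff} and \eqref{Vlog}, the third is at most
\[
C|V|\big((N\ell+1)h+N\ell\big)\varsigma\le C(Nh+N)\varsigma .
\]
Hence $\delta\G(s)=-J(s,t_2)\,\delta V+O((b+Nh)\varsigma)$. At $s=\ell$ the left-hand side is bounded by \eqref{outer}, so $\ell|\delta V|\le C(b+Nh)\varsigma$. It follows that $|\delta\phi|\le C(b+Nh)\varsigma$ on $[0,\ell]$. Altogether,
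\[
h\le C(K^{\mu-1}h+K^\mu N+Nh).
\]
We choose $K$ large and $\eta_1$ small and obtain \eqref{osc}.

\emph{Step 3: conclusion.} Now $b\le CN$. Integrating \eqref{ode} and using \eqref{J} and \eqref{Vlog} gives \eqref{CVest} with $V$ in place of $U$. Finally, $|U-V|\le CNt^{-\mu}$ by \eqref{Qdecay}.
\end{proof}

\section{Existence for the full nonlinear system}\label{nonlinear}

\subsection{Construction of the local solution}

\begin{lemma}[Local existence]\label{local}
There are $\eta_*,\epsilon_1>0$ with the following property. For $\phi_0\in\PP_\epsilon$, $\epsilon\le\epsilon_1$ and $T\le2$, the system \eqref{reduced} has exactly one solution on $(0,T]$ with $N\le\eta_*$. It satisfies $N\le C\epsilon$ and $\phi(t)\in\PP_{C\epsilon}$. With values in $A\times Z$, it is analytic in $t\in(0,T)$ and holomorphic in $\phi_0$.
\end{lemma}

\begin{proof}
Let $\phi_*=\Re\phi_0$ and $\zeta=\phi-\phi_0$. Then \eqref{reduced} is \eqref{lin} with
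\begin{equation}\label{localg}
g=c(\phi_0)+\Big(k_*-\int_0^1k(\phi_0+\sigma\zeta)\d\sigma\Big)\zeta+\big(\F_*-\F[\phi_0+\zeta]\big)Q .
\end{equation}
We work with the norm $\sup_{t\le T}([\zeta]_{t;A}+[Q]_{t;Z})$. Proposition~\ref{time} with $\nu=0$ controls it, because $\zeta=e^{-s}\int_0^tQ'$ bounds $\zeta$ for $s\ge0$ when $T\le2$. By Proposition~\ref{force} and Cauchy's estimates, $g$ is a holomorphic function of $(\zeta,Q)$ on a ball of small radius $\eta$. Its value at $0$ is $O(\epsilon)$, and its Lipschitz constant is $O(\epsilon+\eta)$. For small $\eta$ and smaller $\epsilon_1$ we have a contraction, whose fixed point has norm $O(\epsilon)$. Every solution with $N\le\eta_*$ lies in this ball if $\eta_*$ is small.

With $\phi_*$ held fixed, the fixed point is holomorphic in $\phi_0$. For analyticity in time we use Angenent's parameter trick \cite{Angenent}. Replace $\F[\phi_0+\zeta]$ in \eqref{localg} by $\lambda^{-1}\F[\phi_0+\zeta]$. The fixed point is holomorphic in $\lambda$ near $1$. For real $\lambda$ it equals $(\zeta(\lambda t),\lambda Q(\lambda t))$, by uniqueness.
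\end{proof}

\subsection{The global estimate}

For $\phi_0\in\PP_\eta$ with $\eta$ small we define a comparison profile $\phi^\flat$. Let $g_0=\G(\phi_0)$ and $\ell=\ell(t)=\ln(e+t)$, and put
\begin{gather*}
g_1(s,t)=\chi(s-\ell)g_0(s)+\big(1-\chi(s-\ell)\big)\chi(s)\frac s\ell\,g_0(\ell),\\
\G(\phi^\flat)=(1-\chi(t))g_0+\chi(t)g_1,\qquad Q^\flat=-\int_s^\infty e^\sigma\phi^\flat_t(\sigma,t)\d\sigma .
\end{gather*}
The pair $(\phi^\flat,Q^\flat)$ satisfies the second equation of \eqref{reduced}. The values of $\G(\phi^\flat)$ are within $C\eta$ of the interval $\G([-M,M])$, so $\phi^\flat$ is well defined and lies in $\PP_{C\eta}$. Let
\[
d(t)=\begin{cases}\|\phi_0-\cot\theta\|_Y,&t\le2,\\ |g_0(\ell)|/\ell+\|g_0'\|_{C^{2,\mu}([\ell-1,\infty))},&t>2,\end{cases}
\qquad d_*(t)=\sup_{t_1\le t}(t_1/t)^\kappa d(t_1).
\]
Then $d_*\le C\|\phi_0-\cot\theta\|_Y$. On $[\ell,\ell+1]$, the difference $g_0(s)-sg_0(\ell)/\ell$ is $O(d)$ in $C^{3,\mu}$. So the first two derivatives of $g_1$ in $\ell$ are $O(d)$ in $A$, and they vanish for $s\ge\ell+1$. Since $\ell_t=e^{-\ell}$, we obtain
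\begin{equation}\label{flat}
[\phi^\flat-\cot\theta]_{t;Y}+[Q^\flat]_{t;Z}+t\sup_{[t/2,t]}\|\phi^\flat_t\|_A\le Cd(t).
\end{equation}

\begin{proposition}[A priori estimate]\label{apriori}
There is $\eta_2>0$ with the following property. If $\phi_0\in\PP_{\eta_2}$ and a solution of \eqref{reduced} satisfies $\phi(t)\in\PP_{\eta_2}$ and $N(t)\le\eta_2$ on $(0,T]$, then
\[
N(t)+\sup_s|\phi(s,t)-\phi^\flat(s,t)|\le Cd_*(t)\qquad(0<t\le T),
\]
with $C$ independent of $T$.
\end{proposition}

\begin{proof}
Let $\zeta=\phi-\phi^\flat$ and $\bar N(t)=N(t)+t^{-1}\int_0^tN+d(t)$.

\emph{Step 1: the difference in the norm $A$.} We claim that
\begin{equation}\label{zeta}
[\zeta]_{t;A}\le C\bar N(t).
\end{equation}
By \eqref{osc} and \eqref{flat}, it suffices to bound $\sup_s|\zeta(s,t)|$. We have
\begin{equation}\label{far}
|\phi(s,t)-\phi_0(s)|\le e^{-s}\int_0^tN .
\end{equation}
Together with the norm $Y$, this settles the case $t\le2$. For $t>2$ it settles the ranges $s\le0$ and $s\ge\ln t$, since $|\phi^\flat-\phi_0|\le Cd$ in the latter. On $[0,\ln t]$, $\G(\phi)$ is within $CN$ of $-Us$ by \eqref{CVest}, and $\G(\phi^\flat)$ is within $Cd$ of $sg_0(\ell)/\ell$. These two linear functions agree at $0$ and differ by $O(\bar N)$ at $\ln t$. This proves \eqref{zeta}.

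\emph{Step 2: freezing the coefficients at the final time.} Fix $t_0\le T$ and let $\phi_*=\Re\phi(t_0)$. Summing \eqref{osc} over dyadic intervals gives
\[
[\phi-\phi_*]_{t;A}\le C\eta_2\big(1+\ln(t_0/t)\big)\qquad(t\le t_0).
\]
By \eqref{zeta}, the same holds for $\phi^\flat$. The pair $(\zeta,Q-Q^\flat)$ solves \eqref{lin} with
\[
g=c(\phi^\flat)-\F_*Q^\flat+\Big(k_*-\int_0^1k(\phi^\flat+\sigma\zeta)\d\sigma\Big)\zeta+\big(\F_*-\F[\phi]\big)Q .
\]
Therefore $[g]_{t;Y}\le Cd(t)+C\eta_2(1+\ln(t_0/t))\bar N(t)$. Apply Proposition~\ref{time} with $\nu=(1+\kappa)/2$. The factor $(t/t_0)^{\nu-\kappa}$ absorbs the logarithm. Since $\|\zeta\|_Y\le C\|k_*\zeta\|_Y+C\eta_2\|\zeta\|_A$, we get
\[
t_0^\kappa N(t_0)\le C\sup_{t\le t_0}t^\kappa d(t)+C\eta_2\sup_{t\le t_0}t^\kappa\bar N(t).
\]
As $\kappa<1$, we have $\sup t^\kappa\bar N\le C\sup t^\kappa(N+d)$. Take the supremum over $t_0$ up to a given time and absorb the last term. This yields $\bar N\le Cd_*$, and \eqref{zeta} completes the proof.
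\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)--(iii)]
Let $\phi_0\in\PP_\epsilon$ with $\epsilon$ small, possibly complex, and put $\eta=\min\{\eta_2,\eta_*\}$. Let $T_*$ be the supremum of the times up to which \eqref{reduced} has a solution that is analytic in time, with $\phi\in\PP_\eta$ and $N\le\eta$. By Lemma~\ref{local}, $T_*\ge2$. By Proposition~\ref{apriori}, $N\le C\epsilon$ and $\phi\in\PP_{C\epsilon}$ on $(0,T_*)$.

If $T_*<\infty$, apply Lemma~\ref{local} from the time $T_*-1$. Moving the origin of time forward does not increase $\sup N$, so the two solutions agree on the overlap. The extension is analytic in time, and hence $N$ is continuous near $T_*$. If $C\epsilon<\eta$, this contradicts the definition of $T_*$. So the solution is global. It is real for real data, by uniqueness, and Lemma~\ref{equiv} gives (i).

Uniqueness follows from Lemmas~\ref{equiv} and \ref{local} on successive unit intervals. The map $\phi_0\mapsto(\phi(t),Q(t))$ is a finite composition of holomorphic maps, and it is bounded in $A\times Z$ on $\PP_{3\epsilon_*}$, uniformly in $t$. The data satisfying \eqref{data} form a convex set whose $\epsilon_*$-neighbourhood in $A$ lies in $\PP_{3\epsilon_*}$. Cauchy's estimate gives (ii).

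For (iii), \eqref{CVest} and \eqref{far} at $s=\ln t$ give $|U(t)\ln t+g_0(\ln t)|\le Cd_*(t)$. With Proposition~\ref{apriori} and the formula for $\phi^\flat$, we obtain
\[
\mathcal R(t)+N(t)\le Cd_*(t)+C\sup_{s\ge\ln t}|\alpha_0(s)-\theta_\infty|\qquad(t\ge2).
\]
If $\mathcal D_\kappa<\infty$, this gives \eqref{rate}. If we only know that $\alpha_0\to\theta_\infty$, interpolation shows that $\|g_0'\|_{C^{2,\mu/2}([\ell-1,\infty))}\to0$. So $d_*(t)\to0$ when it is formed with $\mu/2$. We choose $\epsilon_*$ small enough for both exponents and conclude that $\mathcal R(t)\to0$.
\end{proof}

\subsection{The contact point}

\begin{proof}[Proof of Theorem~\ref{main}(iv)]
Let $\Lambda=\ln(1/t)$ and $\sigma=\ln r$. The fluid occupies $\{0<\vartheta<\omega(\sigma)\}$, where $\cot\omega=\xi(s)$ and $\sigma=s+\frac12\ln(1+\xi^2)$. By \eqref{far} and the convergence of $\alpha_0$,
\begin{equation}\label{mean}
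\int_{-\Lambda-C}^{C}|\alpha(s,t)-\theta_0|\d s+\int_{-\Lambda}^0|\omega-\theta_0|\d\sigma=o(\Lambda).
\end{equation}
Let $q(\sigma)$ vanish for $\sigma\ge0$, with $q_\sigma=\chi(\sigma+\Lambda)\chi(-\sigma)$. We use \eqref{green} with the stream function $\tilde\psi=y\,q(\ln r)$. Its strain has the polar components $r\mathcal S_{rr}=-r\mathcal S_{\vartheta\vartheta}=q_\sigma\cos\vartheta$ and $r\mathcal S_{r\vartheta}=O(|q_{\sigma\sigma}|)$. By Proposition~\ref{force} with $w=1$, we have $r|\nabla\mb u|\le C$ and $|\mb u|\le C(1+|\sigma|)$, uniformly in $t$. Thus
\[
a(f_Q,\tilde f)=4\int_{-\Lambda}^0\int_0^{\omega(\sigma)}q_\sigma\cos\vartheta\;\partial_\sigma u_r\d\vartheta\d\sigma+O(1).
\]
Extend the Cartesian components of $\mb u$ as constants in $\vartheta$ beyond the surface. Then $\partial_\sigma\mb u$ stays bounded, and by \eqref{mean} we may replace $\omega$ by $\theta_0$ at the cost $o(\Lambda)$. Now integrate by parts in $\sigma$. We have $\mb u=O(1)$ for $r\sim1$, and $\mb u=U\mb e_1+O(1)$ for $r\sim t$ by \eqref{Qdecay} and Lemma~\ref{korn}. Hence
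\[
a(f_Q,\tilde f)=-4U\int_0^{\theta_0}\cos^2\vartheta\d\vartheta+o(\Lambda)=-(2\theta_0+\sin2\theta_0)U+o(\Lambda).
\]
On the other hand, $\tilde Q'$ is bounded, is supported in $[-\Lambda-C,C]$ and has integral $\Lambda+O(1)$. So \eqref{mean} gives $\langle c(\phi),\tilde f\rangle=(\cos\theta-\cos\theta_0)\Lambda+o(\Lambda)$. The two expressions are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(v)]
We write $h=O(e^{\gamma s})$ in $C^{l,\mu}$ if the norms of $h$ over $I_j$ or $S_j$ are $O(e^{\gamma j})$ for $j\le0$, locally uniformly in $t>0$.

Consider the biharmonic equation in the exact wedge, with $\psi$ and the tangential stress prescribed on both sides. Its homogeneous solutions $r^{1+\lambda}h(\vartheta)$ have $h=h_{\vartheta\vartheta}=0$ at both ends. Expanding $h$ in sines gives the exponents $\lambda=l\pi/\theta\pm1$ with $l\in\mathbb Z\setminus\{0\}$. We use the theorem of Maz'ya and Plamenevskii \cite{MP}: an elliptic problem in a cone is an isomorphism of weighted H\"older spaces if the line of the weight contains no exponent, and the solutions for two weights agree if no exponent lies between the lines. After a cut-off, this has the following consequence in the strip. Let $0<\gamma<\gamma_1<\pi/\theta-1$. If $f=O(e^{\gamma s})$ in $C^{4,\mu}$, and its bulk, stress and trace data are $O(e^{\gamma_1s})$ in $C^{0,\mu}$, $C^{2,\mu}$ and $C^{4,\mu}$, then $f=O(e^{\gamma_1s})$ in $C^{4,\mu}$.

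Suppose that, for some $\gamma\in(0,1)$,
\begin{equation}\label{rung}
f_Q-Uz=O(e^{\gamma s})\text{ in }C^{4,\mu},\qquad\phi-\cot\theta=O(e^{\gamma s})\text{ in }C^{3,\mu}.
\end{equation}
This holds for $\gamma=\mu$, by \eqref{Qdecay} and the proof of Proposition~\ref{force}. Regard $f_Q-Uz$ as a solution in the exact wedge. The change of coefficients gives data $O(e^{2\gamma s})$, and the slip condition gives the stress datum $Ue^s+O(e^{(1+\gamma)s})$. The trace is $O(e^s)$, since $Q'=e^s\phi_t$ with $\phi_t\in A$. So the first half of \eqref{rung} holds for all $\gamma_1<\min\{2\gamma,1\}$. The second half then follows from \eqref{Fprime} and $c(\phi)=\F Q$. By iteration, \eqref{rung} holds for all $\gamma<1$.

All time derivatives of $\phi$ are locally bounded in $A$. The Landau--Kolmogorov inequality in $t$ therefore gives $\phi_t=O(e^{\gamma s})$ for all $\gamma<1$, so that $\Phi-U=O(e^{(1+\gamma)s})$. The function $\psi_*$ is biharmonic and vanishes on both sides of the exact wedge. Its tangential stress is $1$ on the substrate and $0$ on the surface. After subtracting $U\psi_*$, all data are $O(e^{2\gamma s})$. Since $1+\beta<\min\{2,\pi/\theta-1\}$, we obtain
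\[
\psi=Uy+U\psi_*+O(r^{2+\beta}),
\]
with the corresponding bounds on four derivatives. Here the return from the exact wedge to the fluid domain costs $O(r^{2+\gamma})$. This is the expansion of $\mb u$. As $\Delta\psi_*=(\theta-\vartheta)/\theta$, the equation $\nabla p=\Delta\mb u$ gives the expansion of $p$. The normal stress balance then reads $-X_{yy}\sin^3\alpha=(U/\theta)\ln y+\text{const}+O(y^\beta)$, and one integration gives the expansion of $X_y$.
\end{proof}

\subsection{Large data}

\begin{proof}[Proof of Proposition~\ref{large}]
For small $\delta>0$ let $X_0(0)=0$ and
\[
\partial_yX_0=\cot\theta+(\cot\delta-\cot\theta)\,\chi\big((y-1)/\delta\big).
\]
Suppose that there is a global solution. In this proof $C$ depends only on $\theta$, and $l$ denotes arclength. Let $\mb t=(\cos\alpha,\sin\alpha)$, let $D(t)=a(\mb u,\mb u)$ be the dissipation, and put
\[
W(t)=\int\big(1-\cos(\alpha-\delta)\big)\d l .
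\]
Then $W(0)\le C$.

\emph{Step 1: the energy identity.} Let $\mb v$ be divergence-free, tangent to the substrate and of bounded support, with $r|\nabla\mb v|=O(r^\mu)$. Let $\tilde Q$ be its flux. By \eqref{class} and the contact angle condition,
\begin{equation}\label{weak}
a(\mb u,\mb v)=-v_1|_{r=0}\cos\theta-\int\mb t\cdot\partial_l\mb v\d l=\int(\cos\theta-\cos\alpha)\tilde Q'\d s .
\end{equation}
By \eqref{far}, $\alpha-\delta=O(e^{-s})$ at infinity. Together with \eqref{Qdecay}, which needs no smallness, this justifies $W_t=\int(\cos\alpha-\cos\delta)Q'\d s$. In \eqref{weak} take the stream function $\psi$ cut off at $r\sim e^n$. As $n\to\infty$, the right-hand side tends to $(\cos\delta-\cos\theta)U-W_t$. Both $\mb u$ and $r\nabla\mb u$ are bounded, so the cut-off error on the left is $O(\|\mathcal S(\mb u)\|_{L^2(r\sim e^n)})$. This error is bounded, whence $D<\infty$, and so it tends to $0$. Thus
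\begin{equation}\label{energy}
W(t)+\int_0^tD=W(0)+(\cos\delta-\cos\theta)X(0,t).
\end{equation}
For $\alpha\ge\pi/2$ we have $1-\cos(\alpha-\delta)\ge(2-\delta)|\cos\alpha|$. So the total overhang satisfies $\int(X_y)_-\d y\le W/(2-\delta)$. Since $1-\cos\theta<2$, there is $R=R(\theta)$ such that, for small $\delta$,
\begin{equation}\label{receded}
X(0,t)=R\quad\Longrightarrow\quad\min_yX(y,t)\ge x_*:=1+|\cot\theta| .
\end{equation}
Let $T\le\infty$ be the first time at which $X(0,t)=R$. For $t<T$ the quantities $W$, $\int_0^tD$, $|X(0,t)|$ and the overhang are at most $C$. In particular $\int(\alpha-\delta)^2\d l\le C$. For $1\le\Lambda\le1/\delta$, the part of the surface in $\{x\le2\Lambda\}$ therefore lies in $\{l\le C\Lambda\}$. There $\int\alpha^2\d l\le C$ and $y\le C\sqrt\Lambda$.

\emph{Step 2: the contact point recedes.} In \eqref{weak} take $\mb v=(q,-yq_x)$ with $q(x)=1-\chi(x/\Lambda-1)$. Then $\mb t\cdot\partial_l\mb v=q_x\cos2\alpha-yq_{xx}\sin\alpha\cos\alpha$, while $\int q_x\cos\alpha\d l=-1$ for $\Lambda\ge C$. Hence $a(\mb u,\mb v)=1-\cos\theta+O(1/\Lambda)$. Fixing $\Lambda$ large, we get $D\ge1/C$ by the Cauchy--Schwarz inequality. So $T\le C$.

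\emph{Step 3: little fluid travels far.} Let $\mathsf m(x,t)=\int(x-X(y,t))_+\d y$ be the area of the fluid to the left of $x$, and let $\mathsf m_\Lambda(t)$ be its mean over $\Lambda<x<2\Lambda$. Incompressibility gives
\[
\partial_t\mathsf m_\Lambda=-\Lambda^{-1}\int_{\Omega_t\cap\{\Lambda<x<2\Lambda\}}u_1 .
\]
Let $(x,y)\in\Omega_t$. By the bound on the overhang, the fluid contains $[x_1,\infty)\times(0,y]$ with $x_1=x+C$. Integrate the strain along the segments from $(x_1,y)$ to $(x,y)$, to $(x_1,0)$ and to $(x_1+y,0)$. This gives
\[
|u_1(x,y)|\le|u_1(x_1+y,0)|+\int_x^{x_1}|\mathcal S|(\sigma,y)\d\sigma+C\int_0^y\big(|\mathcal S|(x_1,\sigma)+|\mathcal S|(x_1+y-\sigma,\sigma)\big)\d\sigma .
\]
Suppose that the fluid in $\{x<2\Lambda\}$ has height at most $H$ for $t\le T$, where $1\le H\le C\sqrt\Lambda$. Integrating, we find
\[
|\mathsf m_\Lambda(t)-\mathsf m_\Lambda(0)|\le CH^{3/2}\Lambda^{-1/2}\int_0^T\sqrt D\le CH^{3/2}\Lambda^{-1/2}.
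\]
With $H=C\sqrt\Lambda$ this gives $\mathsf m_\Lambda(t)\le C\Lambda$. A fluid point $(x,y)$ with $x<2\Lambda$ forces $\mathsf m_{3\Lambda}\ge(\Lambda-C)y$. So we may in fact take $H=C$ when $C\le\Lambda\le1/(3\delta)$. Computing $\mathsf m_\Lambda(0)$, we obtain for fixed large $\Lambda$, as $\delta\to0$,
\begin{equation}\label{mass}
\mathsf m_\Lambda(T)=\tfrac32\Lambda-\tfrac12\cot\theta+O(\Lambda^{-1/2})+o(1).
\end{equation}

\emph{Step 4: the contradiction.} Because the surface is a graph over $y$, the function $\mathsf m(\cdot,T)$ is convex. It vanishes at $x_*$ by \eqref{receded}. Hence $\mathsf m(2x,T)\ge(2+x_*/x)\,\mathsf m(x,T)$ for $x>x_*$, and so
\[
\mathsf m_{2\Lambda}(T)-2\mathsf m_\Lambda(T)\ge\frac{x_*}{2\Lambda}\mathsf m_\Lambda(T).
\]
Insert \eqref{mass}. For $\Lambda$ large and then $\delta$ small, the left-hand side is close to $\frac12\cot\theta$ and the right-hand side is close to $\frac34x_*$. This is impossible.
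\end{proof}

\end{document}
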